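\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
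\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Density of multiples in families of abelian varieties]{Density of the multiples of a point in families of real abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish Mazur's density conjecture for almost all integral fibres of a one-parameter family of abelian varieties of positive rank. More precisely, let $A$ be a simple non-isotrivial abelian variety over $\Q(t)$ and let $P\in A(\Q(t))$ have infinite order. Then there is $\delta>0$ such that, for all but $O(X^{1-\delta})$ integers $n$ with $|n|\le X$, the real closure of the group generated by $P_n$ contains the identity component of $A_n(\R)$. For a simple abelian variety of dimension $g$, density was previously known when the rank is at least $g^2-g+1$. The conjecture for an arbitrary individual abelian variety remains open.
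\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

If $A$ is an abelian variety of dimension $g$ over $\R$, then the identity component $A(\R)^0$ is isomorphic to $(\R/\Z)^g$. We call a point $P\in A(\R)$ \emph{dense} if the closure of $\Z P$ in the real topology contains $A(\R)^0$. When $A$ and $P$ are defined over $\Q(t)$, we write $A_n$ and $P_n$ for their specializations at $t=n$; these exist for all but finitely many $n$.

We prove the following specialization theorem.

\begin{theorem}
\label{thm:main}
Let $A$ be a simple abelian variety over $\Q(t)$ which is not isotrivial, and let $P\in A(\Q(t))$ be a point of infinite order. There exists $\delta>0$ such that $P_n$ is dense for all but $O(X^{1-\delta})$ integers $n$ with $|n|\le X$.
\end{theorem}

In particular, the conclusion of the next conjecture holds for $A_n$ when $n$ runs through a set of integers of density $1$.

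\begin{conjecture}[Mazur \cite{Mazur}]
\label{conj:Mazur}
Let $A$ be a simple abelian variety over $\Q$. If $A(\Q)$ has positive rank, then the closure of $A(\Q)$ in $A(\R)$ contains $A(\R)^0$.
\end{conjecture}

We do not prove Conjecture~\ref{conj:Mazur} in full, and our argument does not tell which fibres, if any, are exceptional.

Conjecture~\ref{conj:Mazur} is a case of Mazur's prediction that a Zariski dense set $V(\Q)$ on a smooth variety $V$ is dense in a union of components of $V(\R)$. That prediction fails for certain surfaces \cite{CSS}, but it is still expected for abelian varieties. The results closest to Theorem~\ref{thm:main} are these.
\begin{itemize}
\item For $g=1$ the conjecture is elementary, since an infinite subgroup of a circle is dense. In that case Theorem~\ref{thm:main} follows from the specialization theorem of Silverman \cite{Silverman}, which shows that $P_n$ has infinite order for all but finitely many $n$.
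\item Waldschmidt \cite{Waldschmidt} proved the conjecture when the rank of $A(\Q)$ is at least $g^2-g+1$. As far as we know, this is still the best general result for $g\ge 2$. It does not apply to the group generated by one prescribed point.
\item Roy \cite{Roy} constructed dense subgroups of small rank in tori attached to number fields, and Prasad \cite{Prasad} formulated an analogue of Conjecture~\ref{conj:Mazur} for tori.
\end{itemize}

Our method works over any base curve, for nonintegral parameters, and for families which are isotrivial or not simple. We only have to exclude sections which, up to torsion, become constant in a nonzero quotient of the family. The remaining sections are called \emph{nondegenerate}; see Definition~\ref{def:nondeg}.

\begin{theorem}
\label{thm:general}
Let $K\subset\R$ be a number field, let $S$ be a smooth geometrically connected curve over $K$, and let $t$ be a nonconstant regular function on $S$. Let $P$ be a nondegenerate section of an abelian scheme $\cA\to S$ of positive relative dimension. Call $\xi\in\Q$ \emph{exceptional} if there is $s\in S(\R)$ such that $t(s)=\xi$ and $P(s)$ is not dense.

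For each $\lambda\ge0$ there exist $\delta,C>0$ with the following property: if $X\ge1$ and $v\le X^\lambda$ is a positive integer, then at most $CvX^{1-\delta}$ of the numbers $\xi\in\frac1v\Z$ with $X\le|\xi|\le 2X$ are exceptional.
\end{theorem}

For constant families we recover a statement of the kind that Waldschmidt's method gives from subgroups of large rank.

\begin{cor}
\label{cor:generator}
Every abelian variety $A$ over $\Qbar\subset\C$ has a point $P\in A(\Qbar)$ such that $\Z P$ is dense in $A(\C)$ for the complex topology.
\end{cor}

By Kronecker's theorem, $P_n$ fails to be dense exactly when certain determinants of abelian integrals satisfy a linear relation over $\Z$. No bound is available for the coefficients of this relation. The real parameters where some relation holds form a countable dense set, which could a priori contain $\Q$. We rule this out with the following result. The $G$-systems in its statement are recalled in Subsection~\ref{subsec:G}; they include all Picard--Fuchs systems over $\Q(x)$.

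\begin{theorem}
\label{thm:independence}
Let $Y$ be a fundamental matrix of a $G$-system over $\Q(x)$, defined for large real $x$. Let $f_1,\dots,f_m$ be $\C(x)$-linear combinations of the entries of $Y$ which are linearly independent over $\C(x)$.

For each $\lambda\ge0$ there exist $\delta,C>0$ with the following property: if $\xi\ge C$ is a rational number with denominator at most $\xi^\lambda$, then there are at most $C$ integers $b\in[0,\xi^\delta]$ for which $f_1(\xi+b),\dots,f_m(\xi+b)$ are linearly dependent over $\Q$.
\end{theorem}

For algebraic functions, a gap statement of this shape underlies D\"orge's proof of Hilbert's irreducibility theorem \cite{Dorge}. Our proof uses Siegel's method for $G$-functions \cite{Siegel}, as developed by Galochkin \cite{Galochkin}, Bombieri \cite{Bombieri} and Andr\'e \cite{Andre-book}; its connection with Hilbert's theorem is studied in \cite{Debes}. The closest earlier work is by Baldi, Binyamini and Urbanik \cite{BBU}, who use $G$-functions to show that Hodge generic algebraic points are dense in families over $\Qbar$. In view of that paper, we claim no priority for the idea of comparing several parameters in order to remove transcendental constants. What is needed here is a bound for the exceptional integers, and these accumulate at a point where the family may degenerate in an arbitrary way.

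Siegel's method requires power series with algebraic coefficients, whereas the expansions of abelian integrals at infinity involve logarithms and transcendental constants. However, for an integer $b$ the matrix $Y(x+b)Y(x)^{-1}$ is, in a suitable basis, a power series in $1/x$ with rational coefficients. We apply the method to the tensor product of $k$ such matrices. If the entries of $Y$ span a space of dimension $\mu$ over $\C(x)$, then the entries of this product span a space of dimension about $\mu^k$. When all $k$ shifts are exceptional, their values span a space of dimension only about $(\mu-1)^k$. The unknown constants cost a factor polynomial in $k$, which cannot make up the difference.

Section~\ref{sec:facts} fixes notation and collects the facts we quote. Section~\ref{sec:aux} contains two results of functional independence and the Diophantine estimate. The statements above are proved in Section~\ref{sec:proof}.

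\section{Properties of $G$-systems and abelian schemes}
\label{sec:facts}

\subsection{Notation}
We write $\|\cdot\|$ for the maximum norm of a vector and for the associated operator norm of a matrix. The product of two $\Q$-subspaces of $\C$ is the span of the products of their elements. There are at most $(k+1)^\tau$ monomials of degree $k$ in $\tau$ variables, so the $k$-th power of a subspace of dimension $\tau$ has dimension at most $(k+1)^\tau$.

\subsection{$G$-systems}
\label{subsec:G}
Consider a system $y'=Gy$ with $G\in M_\nu(\Q(x))$, and choose a nonzero $q\in\Z[x]$ such that $qG$ has entries in $\Z[x]$. For a fundamental matrix $Y$ we put
\[
U(x,h):=Y(x+h)Y(x)^{-1}=\sum_{l\ge0}U_l(x)h^l .
\]
This does not depend on $Y$, since $U_0$ is the identity and
\begin{equation}
\label{eq:recurrence}
(l+1)U_{l+1}=U_l'+U_lG .
\end{equation}
The matrix $q^lU_l$ has entries in $\Q[x]$. Let $d_j$ be the least positive integer such that $d_jq^lU_l$ has entries in $\Z[x]$ for all $l\le j$. The system is a \emph{$G$-system} if it satisfies Galochkin's condition: $d_j\le c^j$ for some constant $c$ and all $j$.

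The following results are due to Katz, Bombieri, Andr\'e and others; see \cite[Chapters~IV and~V]{Andre-book} and \cite{DGS}.

\begin{fact}
\label{fact:G}
\begin{itemize}
\item[(i)] Being a $G$-system depends only on the differential module over $\Q(x)$ defined by the system. The property is preserved by extensions and tensor products.
\item[(ii)] The Gauss--Manin connection on the de Rham cohomology of a smooth proper $\Q(x)$-scheme defines a $G$-system.
\item[(iii)] All singularities of a $G$-system, including $\infty$, are regular. Thus, if $z$ is a local parameter at a point of $\mathbb P^1(\C)$, the entries of $Y$ and $Y^{-1}$ are finite sums of terms $z^a(\log z)^l\phi(z)$ with $\phi$ holomorphic.
\end{itemize}
\end{fact}

By (iii), the cyclic vector lemma and Fuchs' criterion, a change of basis in $\GL_\nu(\Q(x))$ brings any $G$-system to a form in which $G(x)=O(1/x)$ at infinity. We then say that the system is \emph{normalized}.

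We also use Schlesinger's density theorem \cite[Theorem~5.8]{vdPS}, in the form it takes after the Galois correspondence is applied.

\begin{fact}
\label{fact:Schlesinger}
Let $\cF$ be the field generated over $\C(x)$ by the entries of a fundamental matrix of a system with only regular singularities. An element of $\cF$ fixed by the monodromy group lies in $\C(x)$.
\end{fact}

\subsection{Abelian schemes}
\label{subsec:abelian}
Let $S$ be a smooth connected complex curve. A section of an abelian scheme $\cB\to S$ is \emph{constant} if it is the image of a point of $B_0(\C)$ under a homomorphism $B_0\times S\to\cB$, for some complex abelian variety $B_0$. The zero section is constant.

\begin{definition}
\label{def:nondeg}
A section $P$ of an abelian scheme $\cA\to S$ is \emph{nondegenerate} if, for every surjective homomorphism from $\cA$ onto a nonzero abelian scheme over $S$, no positive multiple of the image of $P$ is constant. Over a subfield of $\C$, we apply this definition after extending scalars to $\C$.
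\end{definition}

This property is unchanged when $S$ is replaced by a nonempty open subset, or $P$ by a positive multiple.

Let $H$ be the local system on $S(\C)$ with fibres $H_1(\cA_s(\C),\Q)$. For a section $P$, let $H_P$ be the local system with fibres
\[
\{(z,j)\in\Lie(\cA_s)\times\Z : \exp(z)=jP(s)\}\otimes\Q .
\]
Where $P(s)\ne0$, this is the relative homology group $H_1(\cA_s(\C),\{0,P(s)\};\Q)$. We have an exact sequence
\begin{equation}
\label{eq:extension}
0\lra H\lra H_P\lra\Q\lra0
\end{equation}
of admissible variations of mixed Hodge structure; see \cite{SZ,Andre-MT}.

\begin{fact}
\label{fact:Hodge}
\begin{itemize}
\item[(i)] \textup{(Deligne \cite[4.2.6 and 4.4.3]{Deligne})} The local system $H$ is semisimple. Each subvariation of Hodge structure of $H$ is the homology of an abelian subscheme of $\cA$.
\item[(ii)] \textup{(Steenbrink--Zucker \cite{SZ})} The space $E$ of homomorphisms of local systems $H_P\to H$ has a mixed Hodge structure for which evaluation $H_P\to\Hom(E,H)$ is a morphism of variations.
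\item[(iii)] \textup{(Manin's theorem of the kernel \cite{Manin})} If \eqref{eq:extension} splits as a sequence of local systems, then a positive multiple of $P$ is constant.
\end{itemize}
\end{fact}

For a real abelian variety $A$, the group $A(\R)/A(\R)^0$ is killed by $2$. Kronecker's theorem therefore reads as follows.

\begin{fact}
\label{fact:Kronecker}
Let $A$ be a real abelian variety of dimension $g$, and let $\gamma_1,\dots,\gamma_g$ be a basis of the kernel of $\exp\colon\Lie A(\R)\to A(\R)^0$. For $P\in A(\R)$, write $2P=\exp(\beta_1\gamma_1+\dots+\beta_g\gamma_g)$ with $\beta_j\in\R$. Then $P$ is dense if and only if $1,\beta_1,\dots,\beta_g$ are linearly independent over $\Q$.
\end{fact}

\section{Auxiliary results}
\label{sec:aux}

\subsection{The monodromy of a nondegenerate section}
\label{subsec:monodromy}

We keep the notation of Subsection~\ref{subsec:abelian} and identify local systems with their fibres at a base point. The \emph{translation} by $\gamma\in H$ is the automorphism of $H_P$ which fixes $H$ pointwise and adds $\gamma$ to every element lying over $1\in\Q$. The next proposition goes back to Andr\'e \cite{Andre-MT}; see also Bertrand \cite{Bertrand}. We give the proof because we allow $\cA$ to have a constant part.

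\begin{prop}
\label{prop:translations}
If $P$ is nondegenerate, then the Zariski closure of the monodromy group of $H_P$ contains all translations.
\end{prop}

\begin{proof}
Let $\mathbf G$ be this Zariski closure, an algebraic group over $\Q$. The kernel of $\mathbf G\to\GL(H)$ is the group of translations by a monodromy-stable subspace $V\subset H$. The quotient $\mathbf G/V$ is reductive by Fact~\ref{fact:Hodge}~(i). It acts on $H_P/V$, so there is an equivariant retraction $H_P/V\to H/V$.

Suppose that $V\ne H$. By semisimplicity $H/V$ embeds in $H$, and we obtain a homomorphism of local systems $H_P\to H$ which is nonzero on $H$. Consider the evaluation map $\epsilon\colon H_P\to\Hom(E,H)$ of Fact~\ref{fact:Hodge}~(ii). Then $V':=H\cap\ker\epsilon$ is a subvariation of Hodge structure different from $H$. Hence $H/V'$ is the homology of a nonzero quotient $\cB$ of $\cA$.

The local system $\Hom(E,H)$ is semisimple, so it retracts onto $\epsilon(H)\cong H/V'$. Composing with $\epsilon$ gives a splitting of
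\[
0\lra H/V'\lra H_P/V'\lra\Q\lra0 .
\]
This is the sequence \eqref{eq:extension} for the image of $P$ in $\cB$. By Fact~\ref{fact:Hodge}~(iii), a positive multiple of that image is constant, contrary to the hypothesis.
\end{proof}

\subsection{Products of shifted solutions}
\label{subsec:shifts}

For the rest of this section we fix a normalized $G$-system $y'=Gy$ of size $\nu$, and a fundamental matrix $Y$ defined for large real $x$. Let $q$ be as in Subsection~\ref{subsec:G}, and let $\Sigma\subset\C$ be its set of zeros. Let $W$ be the $\C(x)$-span of the entries of $Y$, and let $w_1,\dots,w_\mu$ be a basis of $W$.

Choose $x_1\ge1$ and $c_0\ge0$ such that $\Sigma$ lies in the disc $|x|<x_1$ and $\|G(x)\|\le c_0/|x|$ for $|x|\ge x_1$. Gronwall's inequality along the segment from $x$ to $x+h$ gives
\begin{equation}
\label{eq:Gronwall}
\|U(x,h)^{\pm1}\|\le e^{c_0}\qquad\text{for }|x|\ge2x_1\text{ and }|h|\le|x|/2 .
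\end{equation}

Given nonnegative integers $b_1,\dots,b_k$, let $F(x)$ be the column vector formed by the $N_0:=\nu^{2k}$ entries of
\[
U(x,b_1)\otimes\dots\otimes U(x,b_k).
\]
By \eqref{eq:Gronwall}, $F$ is single-valued and holomorphic in a neighbourhood of $\infty$. We denote by $N$ the dimension of the $\Q(x)$-span of its coordinates.

\begin{prop}
\label{prop:functional}
If the sets $\Sigma-b_1,\dots,\Sigma-b_k$ are pairwise disjoint, then
\[
\mu^k\le(k+1)^{\nu^2}N .
\]
\end{prop}

\begin{proof}
We first show that the $\mu^k$ products $w_{j_1}(x+b_1)\cdots w_{j_k}(x+b_k)$ are linearly independent over $\C(x)$. Let $\cF$ be the field generated over $\C(x)$ by the entries of $Y(x+b_i)$ for $i<k$. By induction on $k$, it is enough to see that the functions $w_j(x+b_k)$ are linearly independent over $\cF$.

Otherwise, take a relation $\sum_ja_jw_j(x+b_k)=0$ over $\cF$ with as few nonzero terms as possible, and with one coefficient equal to $1$. Put $\Sigma':=\bigcup_{i<k}(\Sigma-b_i)$. The fundamental group of $\C\setminus\Sigma'$ is generated by loops which run along a path to a small circle about a point of $\Sigma'$ and return along the same path. By disjointness, these loops can be chosen so that they avoid $\Sigma-b_k$ and are contractible in its complement. Continuation along such a loop preserves $\cF$ and fixes each $w_j(x+b_k)$. By minimality it fixes each $a_j$. Fact~\ref{fact:Schlesinger} then gives $a_j\in\C(x)$ for all $j$, which is impossible because the $w_j$ form a basis of $W$.

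The $\mu^k$ products lie in the $\C(x)$-span of the entries of
\[
Y(x+b_1)\otimes\dots\otimes Y(x+b_k)=\bigl(U(x,b_1)\otimes\dots\otimes U(x,b_k)\bigr)\,Y(x)^{\otimes k}.
\]
Each of these entries is a sum of terms, every one of which is a coordinate of $F$ times a monomial of degree $k$ in the entries of $Y(x)$. So the span has dimension at most $(k+1)^{\nu^2}N$.
\end{proof}

We now record the differential and arithmetic properties of $F$. The functions
\[
x\longmapsto\bigl(Y(x+b_1)\otimes\dots\otimes Y(x+b_k)\bigr)\,Z\,\bigl(Y(x)^{-1}\bigr)^{\otimes k},
\]
where $Z$ is a constant matrix, are the solutions of a system
\begin{equation}
\label{eq:big}
y'=\widetilde Gy,\qquad \widetilde G\in M_{N_0}(\Q(x)).
\end{equation}
The vector $F$ is one of them. Put
\[
Q(x):=q(x)\prod_{i=1}^kq(x+b_i),\qquad \kappa:=1+\deg Q=1+(k+1)\deg q .
\]
The singularities of \eqref{eq:big} are regular, and the finite ones are zeros of $Q$. Every solution satisfies $y(x+h)=\cU(x,h)y(x)$, where $\cU(x,h)=\sum_l\cU_l(x)h^l$ is the matrix of the linear map
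\[
Z\longmapsto\bigl(U(x+b_1,h)\otimes\dots\otimes U(x+b_k,h)\bigr)\,Z\,\bigl(U(x,h)^{-1}\bigr)^{\otimes k}.
\]

\begin{lemma}
\label{lem:denominators}
Let $a$ be the leading coefficient of $q$, and write $F=\sum_{j\ge0}F_jx^{-j}$.
\begin{itemize}
\item[(i)] The vector $d_j^{\,k}a^jF_j$ has integer coordinates.
\item[(ii)] The matrix $d_l^{\,2k}Q^l\cU_l$ has entries in $\Z[x]$, and $\cU_l=O(x^{-l})$ at infinity.
\end{itemize}
\end{lemma}

\begin{proof}
The system is normalized, so \eqref{eq:recurrence} gives $U_l=O(x^{-l})$. The entries of $d_lU_l$ are polynomials over $\Z$ divided by $q^l$. Expanding in $1/x$, we find that their coefficients of $x^{-j}$ lie in $a^{-j}\Z$, and vanish for $j<l$. Hence the coefficient of $x^{-j}$ in $U(x,b_i)=\sum_lU_l(x)b_i^l$ has denominator dividing $d_ja^j$. Since $d_j$ divides $d_{j+1}$, multiplying $k$ such series proves (i).

For (ii), note that $U(x,h)^{-1}=U(x+h,-h)=\sum_lU_l(x+h)(-h)^l$. If $u\in\Z[x]$, then the coefficient of $h^i$ in $u(x+h)/q(x+h)^l$ lies in $q^{-l-i}\Z[x]$. So the coefficient of $h^l$ in $U(x,h)^{-1}$ has entries in $d_l^{-1}q^{-l}\Z[x]$ and is $O(x^{-l})$. The same holds for $U(x+b_i,h)$, with $q(x+b_i)$ in place of $q(x)$. Each entry of $\cU$ is a product of $2k$ series of these two kinds.
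\end{proof}

\subsection{A lower bound for the rank of the values}
\label{subsec:rank}

The following estimate is proved by Siegel's method. Its point is that the shifts $b_i$ may be as large as a fixed power of the parameter.

\begin{prop}
\label{prop:rank}
Let $k\ge1$ and $\lambda\ge0$. There exist $\delta\in(0,1/2]$ and $\xi_0$, depending only on $k$, $\lambda$ and the given system, with the following property. Let $\xi\ge\xi_0$ be a rational number with denominator $v\le\xi^\lambda$, let $b_1,\dots,b_k$ be integers in $[0,\xi^\delta]$, and let $r$ be the dimension of the $\Q$-span of the coordinates of $F(\xi)$. Then
\[
N\le4(1+\lambda)\kappa r .
\]
\end{prop}

\begin{proof}
Let $B\ge2$ be an upper bound for the $b_i$, put $\rho:=2x_1B$, and assume that $\xi\ge2\rho$. The positive constants $c_1,\dots,c_4$ below depend only on $k$ and the given system. Note that $1\le N\le N_0$.

Let $D$ be a large even integer and put $M:=(N-\frac12)D$. Choose a set $I$ of $N$ coordinates of $F$ which are linearly independent over $\Q(x)$.

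\begin{lemma}
\label{lem:Siegel}
There is a nonzero row vector $p\in\Z[x]^{N_0}$, supported on $I$, of degree at most $D$ and with coefficients bounded by $B^{c_1D}$, such that $R:=pF$ satisfies
\begin{equation}
\label{eq:remainder}
|R(x)|\le B^{c_2D}|x|^{D-M}\qquad\text{for }|x|\ge\rho .
\end{equation}
Moreover, $R\ne0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Siegel}]
By \eqref{eq:Gronwall} we have $\|F(x)\|\le e^{kc_0}$ for $|x|\ge\rho$, and therefore $\|F_j\|\le e^{kc_0}\rho^j$. We require that the coefficients of $x^D,x^{D-1},\dots,x^{D-M+1}$ in $pF$ vanish. These are $M$ linear equations in $N(D+1)$ unknowns. After multiplication by $d_M^{\,k}a^M$, their coefficients are integers by Lemma~\ref{lem:denominators}~(i), of absolute value at most $d_M^{\,k}|a|^Me^{kc_0}\rho^M$. The exponent in Siegel's lemma is
\[
\frac{M}{N(D+1)-M}\le2N_0 .
\]
Together with Galochkin's condition, this gives a nonzero solution bounded by $B^{c_1D}$.

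The function $x^{M-D}R(x)$ is holomorphic on $|x|\ge\rho$, including at $\infty$, and it is bounded by $B^{c_2D}$ on the circle $|x|=\rho$. The maximum principle yields \eqref{eq:remainder}. Finally, $R\ne0$ by the choice of $I$.
\end{proof}

Define row vectors $p_j\in\Q(x)^{N_0}$ by $p(x+h)\cU(x,h)=\sum_jp_j(x)h^j$. For any solution $y$ of \eqref{eq:big} near $\xi$ we have
\begin{equation}
\label{eq:Taylor}
p(\xi+h)y(\xi+h)=\sum_{j\ge0}p_j(\xi)y(\xi)\,h^j .
\end{equation}
For $j\le D$, Lemma~\ref{lem:denominators}~(ii) shows that the entries of $d_D^{\,2k}Q^Dp_j$ are polynomials over $\Z$ of degree at most $\kappa D$. Thus
\[
L_j:=v^{\kappa D}d_D^{\,2k}Q(\xi)^Dp_j(\xi)\in\Z^{N_0}\qquad(0\le j\le D).
\]
Here $Q(\xi)\ne0$, and $|Q(\xi)|\le c_3\xi^{\kappa-1}$ because $b_i\le\xi$. We apply Cauchy's inequality on the circle $|h|=1$ twice. The first application is to $p(\xi+h)\cU(\xi,h)$, using \eqref{eq:Gronwall}. The second is to $R(\xi+h)$, using \eqref{eq:remainder} and \eqref{eq:Taylor}. This gives
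\begin{equation}
\label{eq:forms}
\|L_j\|\le B^{c_4D}(v\xi)^{\kappa D},\qquad
|L_jF(\xi)|\le B^{c_4D}(v\xi)^{\kappa D}\xi^{-M}.
\end{equation}

Next we need to know that enough of these linear forms are independent. The argument is the usual proof of Shidlovskii's lemma for Fuchsian systems.

\begin{lemma}
\label{lem:zero}
If $D$ is large enough in terms of $\xi$ and the $b_i$, then $\Q^{N_0}$ is spanned by $L_0,\dots,L_D$ together with the rational row vectors $u$ satisfying $uF(\xi)=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:zero}]
Let $\OO\subset\Q(x)$ be the local ring at $\xi$, and let $\cR$ be the module of row vectors $u\in\OO^{N_0}$ with $uF=0$. It is a direct summand of $\OO^{N_0}$ of rank $N_0-N$; let $(u_i)$ be a basis. The module $\cR$ is stable under $u\mapsto u'+u\widetilde G$. So, for any solution $y$ of \eqref{eq:big} near $\xi$, the functions $u_iy$ satisfy a linear system which is nonsingular at $\xi$. Hence they all vanish identically as soon as they all vanish at $\xi$. The solutions $y$ for which this happens form a space $\cS$ of dimension $N$. It contains $F$, and it is stable under monodromy because the $u_i$ are rational.

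Consider the space of functions $p\cS=\{py:y\in\cS\}$. It has dimension $N'\le N$, contains $R\ne0$, and is stable under monodromy. Let $\Omega$ be the Wronskian of a basis of $p\cS$ whose first element is $R$. Analytic continuation multiplies $\Omega$ by nonzero constants, and $\Omega$ has moderate growth at the zeros of $Q$ and at $\infty$. Therefore
\[
\Omega(x)=\text{const}\cdot\prod_\alpha(x-\alpha)^{e_\alpha},
\]
a finite product in which $e_\alpha$ is a nonnegative integer unless $Q(\alpha)=0$.

In the rest of this proof, $O(1)$ denotes a quantity bounded independently of $D$ and $p$. Since $p$ is a polynomial and the singularities are regular, the real part of $e_\alpha$ is at least $-O(1)$ at each zero $\alpha$ of $Q$. As $x\to+\infty$, the function $R$ and its derivatives grow at most like $x^{D-M}$. The other basis elements and their derivatives grow at most like $x^{D+O(1)}$. It follows that $\sum_\alpha\operatorname{Re}e_\alpha\le N'D-M+O(1)$, and so
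\[
0\le\ord_\xi\Omega\le\bigl(N'-N+\tfrac12\bigr)D+O(1).
\]
For large $D$ this forces $N'=N$, which means that $y\mapsto py$ is injective on $\cS$. It also gives $\ord_\xi\Omega\le D/2+O(1)$.

Suppose that $L_0,\dots,L_D$ and the vectors $u_i(\xi)$ do not span $\Q^{N_0}$. Then some nonzero solution $y$ has an initial value $y(\xi)$ which is annihilated by all of them. So $y\in\cS$, and by \eqref{eq:Taylor} the nonzero function $py$ vanishes at $\xi$ to order greater than $D$. Computing the Wronskian in a basis which contains $py$, we get $\ord_\xi\Omega>D-N$. For large $D$ this is a contradiction. As $u_i(\xi)F(\xi)=0$ for all $i$, the lemma follows.
\end{proof}

We return to the proposition. Let $\theta=(\theta_1,\dots,\theta_r)^{T}$ be a $\Z$-basis of the group generated by the coordinates of $F(\xi)$; here $r\ge1$ since $F(\xi)\ne0$. Write $F(\xi)=J\theta$, where $J$ is an integer matrix of rank $r$. Neither $\theta$ nor $J$ depends on $D$.

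A rational row vector $u$ with $uF(\xi)=0$ satisfies $uJ=0$. By Lemma~\ref{lem:zero}, the integer vectors $L_jJ$ therefore span $\Q^r$. Choose $r$ of them which are linearly independent; their determinant has absolute value at least $1$. Cramer's rule and \eqref{eq:forms} give
\[
0<|\theta_1|\le c'\bigl(B^{c_4D}(v\xi)^{\kappa D}\bigr)^r\xi^{-M},
\]
with $c'$ independent of $D$. We take logarithms, divide by $D$ and let $D\to\infty$. The result is
\[
\bigl(N-\tfrac12\bigr)\log\xi\le r\bigl(c_4\log B+\kappa\log(v\xi)\bigr).
\]
Now put $\delta:=\min(1/2,1/c_4)$ and $B:=\xi^\delta$. The conditions $B\ge2$ and $\xi\ge2\rho$ hold once $\xi$ is large. Since $v\le\xi^\lambda$, we obtain
\[
N/2\le r\bigl(1+(1+\lambda)\kappa\bigr)\le2(1+\lambda)\kappa r ,
\]
which is the assertion of Proposition~\ref{prop:rank}.
\end{proof}

\section{Proofs of the main results}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
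A change of basis over $\Q(x)$ does not alter the space $W$, so we may assume that the system is normalized. We use the notation of Subsection~\ref{subsec:shifts}, and choose the basis $w_1,\dots,w_\mu$ of $W$ so that it begins with $f_1,\dots,f_m$.

There are polynomials $\pi\ne0$ and $\pi_{ijl}$ in $\C[x]$ such that
\begin{equation}
\label{eq:entries}
\pi Y_{ij}=\sum_{l=1}^\mu\pi_{ijl}w_l\qquad(1\le i,j\le\nu).
\end{equation}
Let $\Theta\subset\C$ be the $\Q$-span of the coefficients of all the $\pi_{ijl}$, and put $\tau:=\dim\Theta$. Fix $k$ so large that
\begin{equation}
\label{eq:k}
\mu^k>4(1+\lambda)\bigl(1+(k+1)\deg q\bigr)(k+1)^{(\tau+1)\nu^2}(\mu-1)^k .
\end{equation}
Let $\delta$ and $\xi_0$ be given by Proposition~\ref{prop:rank}. We enlarge $\xi_0$ so that $Y$ and the $w_l$ are defined on $[\xi_0,\infty)$ and $\pi$ has no zero there. Let $\sigma$ be a positive integer exceeding the distance between any two points of $\Sigma$.

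Let $\xi\ge\xi_0$ have denominator at most $\xi^\lambda$. Suppose that $f_1(\xi+b),\dots,f_m(\xi+b)$ are linearly dependent over $\Q$ for at least $k\sigma$ integers $b\in[0,\xi^\delta]$. Among these we can choose $b_1,\dots,b_k$ at mutual distance at least $\sigma$. The sets $\Sigma-b_i$ are then pairwise disjoint, so Propositions~\ref{prop:functional} and~\ref{prop:rank} give
\begin{equation}
\label{eq:lower}
\mu^k\le4(1+\lambda)\kappa(k+1)^{\nu^2}r .
\end{equation}

We now bound $r$ from above. Let $W_i$ be the $\Q$-span of $w_1(\xi+b_i),\dots,w_\mu(\xi+b_i)$. By the choice of $b_i$, its dimension is at most $\mu-1$. Let $\Xi$ be the $\Q$-span of the entries of $Y(\xi)^{-1}$. This space has dimension at most $\nu^2$, and it is the same for every $i$. Since $\xi+b_i$ is rational, \eqref{eq:entries} shows that the entries of
\[
\pi(\xi+b_i)\,U(\xi,b_i)=\pi(\xi+b_i)\,Y(\xi+b_i)Y(\xi)^{-1}
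\]
lie in $\Theta\,\Xi\,W_i$. So, after multiplication by the nonzero number $\prod_i\pi(\xi+b_i)$, all coordinates of $F(\xi)$ lie in $(\Theta\,\Xi)^kW_1\cdots W_k$. Hence
\[
r\le(k+1)^{\tau\nu^2}(\mu-1)^k .
\]
Together with \eqref{eq:lower}, this contradicts \eqref{eq:k}. The theorem follows with $C=\max(\xi_0,k\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
It suffices to count positive exceptional numbers, since we may then replace $t$ by $-t$. We may also assume that $X$ is large, and we may remove finitely many points from $S$. Regard $S$ as a scheme over $\Q$. After shrinking $S$, we can arrange that:
\begin{itemize}
\item $t$ is a finite \'etale map onto an open subset of $\mathbb A^1_\Q$;
\item the section $2P$ does not meet the zero section;
\item the invariant differentials of $\cA$ over $S$ have a basis $\omega_1,\dots,\omega_g$.
\end{itemize}

For large $x_0$, the points of $S(\R)$ with $t>x_0$ form finitely many arcs, each mapped bijectively onto $(x_0,\infty)$. It is enough to treat one arc, which we parametrize as $x\mapsto s(x)$ with $t(s(x))=x$. Along this arc choose, continuously in $x$, a basis $\gamma_1,\dots,\gamma_g$ of the kernel of the exponential map of $\cA_{s(x)}(\R)$, and a real logarithm $\gamma_0$ of $2P(s(x))$. We view $\gamma_0,\dots,\gamma_g$ as flat sections of $H_{2P}$. Then $\gamma_0$ lies over $1\in\Q$, and the others lie in $H$.

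For $0\le j\le g$, put
\[
\Pi_j(x):=\Bigl(\int_{\gamma_j}\omega_1,\dots,\int_{\gamma_j}\omega_g\Bigr)^{T},\qquad
\Delta_j:=(-1)^j\det\bigl(\Pi_0,\dots,\widehat{\Pi_j},\dots,\Pi_g\bigr).
\]
The vectors $\gamma_1,\dots,\gamma_g$ form a basis of the real Lie algebra, so $\Delta_0$ has no zero on $(x_0,\infty)$. Write $\Pi_0=\sum_{j=1}^g\beta_j\Pi_j$. Cramer's rule gives
\begin{equation}
\label{eq:Cramer}
\Delta_j=-\beta_j\Delta_0\qquad(1\le j\le g).
\end{equation}
By Fact~\ref{fact:Kronecker}, the point $P(s(x))$ is dense if and only if $\Delta_0(x),\dots,\Delta_g(x)$ are linearly independent over $\Q$. The next two lemmas show that Theorem~\ref{thm:independence} applies to these functions.

\begin{lemma}
\label{lem:G}
The $\Delta_j$ are $\C(x)$-linear combinations of the entries of a fundamental matrix of one $G$-system over $\Q(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
Through $t$, the generic fibres $S_\eta$ and $\cA_\eta$ are smooth proper schemes over $\Q(x)$. Let $\cH$ be the first de Rham cohomology, over $\Q(x)$, of $\cA_\eta$ relative to the union of the sections $0$ and $2P$. With the Gauss--Manin connections, we have an exact sequence of differential modules
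\[
0\lra H^0_{\rm dR}(S_\eta/\Q(x))\lra\cH\lra H^1_{\rm dR}(\cA_\eta/\Q(x))\lra0 .
\]
By Fact~\ref{fact:G}, both $\cH$ and $\cH^{\otimes g}$ define $G$-systems.

The forms $\omega_i$ define classes in $\cH$. The integrals of a basis of $\cH$ over a flat family of relative cycles form a solution of the corresponding system. So the coordinates of each $\Pi_j$ are $\Q(x)$-linear combinations of the coordinates of a solution. Each $\Delta_j$ is a homogeneous polynomial of degree $g$ in these functions, and we may take the system defined by $\cH^{\otimes g}$.
\end{proof}

\begin{lemma}
\label{lem:minors}
The functions $\Delta_0,\dots,\Delta_g$ are linearly independent over $\C(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:minors}]
Suppose that $\sum_ja_j\Delta_j=0$ with $a_j\in\C(x)$. We view this as an identity of meromorphic germs on $S(\C)$. For a linear automorphism $\phi$ of the fibre of $H_{2P}$, let $\Delta_j^\phi$ be defined in the same way as $\Delta_j$, using $\phi\gamma_0,\dots,\phi\gamma_g$. The germ $\sum_ja_j\Delta_j^\phi$ depends polynomially on $\phi$. By analytic continuation it vanishes on the monodromy group, and hence on the Zariski closure of that group.

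By Proposition~\ref{prop:translations}, applied to $2P$, we may take for $\phi$ the translation by $\gamma_i$, where $1\le i\le g$. This adds $1$ to $\beta_i$ and changes neither $\Delta_0$ nor the other $\beta_j$. From \eqref{eq:Cramer} we get $a_i\Delta_0=0$. Thus $a_1=\dots=a_g=0$, and then $a_0=0$ as well.
\end{proof}

Let $\delta$ and $C$ be given by Theorem~\ref{thm:independence} for $\Delta_0,\dots,\Delta_g$; we may assume that $\delta<1$. The set $\frac1v\Z\cap[X,2X]$ consists of $v$ classes modulo $\Z$. Each class is covered by $O(X^{1-\delta})$ sets of the form
\[
\{\xi+b : b\in\Z,\ 0\le b\le\xi^\delta\},\qquad \xi\in\tfrac1v\Z,\quad\xi\ge X .
\]
The denominator of $\xi$ is at most $v\le\xi^\lambda$. So, for $X\ge C$, each of these sets contains at most $C$ parameters $x$ at which $P(s(x))$ is not dense. This gives the bound $O(vX^{1-\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
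Extend $A$ to an abelian scheme over an open subset $S$ of $\mathbb A^1_\Q$. We check that $P$ is nondegenerate. The largest isotrivial abelian subvariety of $A$ is defined over $\Q(t)$, and so it is zero. Hence the only constant section of a quotient of $A_{\C(t)}$ is the zero section. On the other hand, the identity component of the Zariski closure of $\Z P$ is a nonzero abelian subvariety defined over $\Q(t)$, and so it equals $A$. Thus $P$ has infinite order in every nonzero quotient, which proves that $P$ is nondegenerate.

Now apply Theorem~\ref{thm:general} with $\lambda=0$ and $v=1$, and sum over dyadic intervals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generator}]
We may assume that $A\ne0$. Let $A'$ be the Weil restriction of $A$ from $\Qbar$ to $\Qbar\cap\R$. Then $A'(\R)=A(\C)$ is connected, and $A'(\Qbar\cap\R)=A(\Qbar)$. By the theorems of Bertini and Lefschetz, there is a smooth geometrically connected curve $\overline S\subset A'$ which passes through $0$ and generates $A'$. Choose a rational function $t$ on $\overline S$ with a simple pole at $0$, and let $S$ be the complement of its poles. All these data can be defined over a number field $K\subset\R$.

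The inclusion $S\subset A'$ is a section of $A'\times S\to S$. It is nondegenerate, because $S$ has infinite image in every nonzero quotient of $A'_\C$. For each large integer $n$ there is a point $s\in S(\R)$ near $0$ with $t(s)=n$, and this point is algebraic. By Theorem~\ref{thm:general}, it is dense for almost all $n$.
\end{proof}

\begin{remark}
\label{rem:example}
Here is an example in each dimension $g\ge2$. Let $A$ be the Jacobian of
\[
y^2=z^{2g+1}+tz+1,
\]
and let $P$ be the class of the divisor $(0,1)-\infty$. The function $t=-z^{2g}-1/z$ has simple finite critical points with distinct critical values. So the polynomial on the right has Galois group $S_{2g+1}$, and $A$ is simple by Zarhin's theorem \cite{Zarhin}. The fibres over the critical values are irreducible nodal curves, so $A$ is not isotrivial.

At $t=0$ the fibre is smooth and $(2g+1)P_0=0$. If $P$ were torsion, we would therefore have $(2g+1)P=0$. This would give a function $y-u(z)$ with $\deg u\le g$ and $u(z)^2=tz+1$, which is impossible. Thus Theorem~\ref{thm:main} applies: for almost all integers $n$, the class of $(0,1)-\infty$ is dense on the Jacobian of $y^2=z^{2g+1}+nz+1$. Because the saving is a power of $X$, the same holds for almost all primes $n$.
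\end{remark}

\begin{remark}
\label{rem:limits}
In the situation of Theorem~\ref{thm:main}, taking $\lambda$ large in Theorem~\ref{thm:general} shows that, for each $\varepsilon>0$, there are $\gg T^{2-\varepsilon}$ rational parameters $\xi$ of height at most $T$ for which $P_\xi$ is dense. We do not obtain a positive proportion of all rational parameters, since Proposition~\ref{prop:rank} needs $|\xi|$ to exceed a fixed power of the height of $\xi$.

Nor does the method treat a constant section of a constant family, where Lemma~\ref{lem:minors} fails. For a simple abelian variety and a point of infinite order, the conclusion of Theorem~\ref{thm:general} in that case would imply Conjecture~\ref{conj:Mazur} itself.
\end{remark}

\end{document}
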